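\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{On symmetric exchanges among three or more bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
White conjectured that two sequences of bases of a matroid with the same union are connected by symmetric exchanges. Larson has recently disproved this for pairs of bases.

We show that for matroids realizable in characteristic zero a single pair is the only possible obstruction: symmetric exchanges always suffice, provided that the last two bases may be rearranged freely. For these matroids this confirms Laso\'n's conjecture on the complementary basis graph for three or more bases, and it implies that the toric ideal is generated by quadrics. We also prove Laso\'n's conjecture for arbitrary matroids under a mild density condition.
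\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a matroid of rank $r$ on a ground set $E$, with rank function $r(\cdot)$ (we follow \cite{Ox,Sch}). We write $X+e$ and $X-e$ for adding and removing an element. For a field $\K$, the \emph{toric ideal} $I_M$ is the kernel of the homomorphism
$$S_M=\K[y_B:B\text{ a basis}]\rightarrow\K[x_e:e\in E],\qquad y_B\mapsto\prod_{e\in B}x_e.$$
If $M$ is realizable over $\K$, then $I_M$ defines the closure of a torus orbit in a Grassmannian \cite{GGMS}.

A \emph{symmetric exchange} replaces bases $B_1,B_2$ by bases $B_1-e+f$, $B_2-f+e$, where $e\in B_1\setminus B_2$ and $f\in B_2\setminus B_1$. Two sequences of bases are \emph{compatible} if their unions are equal as multisets.

\begin{conjecture}[White 1980, \cite{Wh}]\label{ConjWhite}
For every matroid $M$:
\begin{enumerate}
\item any two compatible sequences of bases are connected by symmetric exchanges,
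\item $I_M$ is generated by the binomials of symmetric exchanges,
\item $I_M$ is generated by quadrics.
\end{enumerate}
\end{conjecture}

Each part implies the next. Laso\'n and Micha\l ek \cite{LM} proved (2) up to saturation, and in full for strongly base orderable matroids. Laso\'n \cite{La} proved it in degrees that are large in terms of the rank. It also holds for graphic matroids \cite{Bl}, in rank three \cite{Ka}, and for sparse paving and paving matroids \cite{Bo,YY}. B\'erczi, M\'atrav\"olgyi and Schwarcz \cite{BMS} settled pairs of bases in regular matroids. Ercan \cite{Er} proved (1) for regular and split matroids, and in rank at most five. In the other direction, $I_M$ need not have a quadratic Gr\"obner basis \cite{BCLLM,DFMR}. Moreover, Larson \cite{Lar} found a binary matroid in which (1) and (2) fail for a pair of bases. This leaves the question of what symmetric exchanges can achieve once a third basis is present.

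Following \cite{La}, call $M$ a \emph{$k$-matroid} if $E$ can be partitioned into $k$ bases, and call a basis \emph{complementary} if it occurs in such a partition. In the \emph{complementary basis graph} two complementary bases are adjacent if one is obtained from the other by replacing a single element.

\begin{conjecture}[Laso\'n, \cite{La}]\label{ConjLason}
The complementary basis graph of a $k$-matroid is connected.
\end{conjecture}

Larson's example refutes the case $k=2$. For $k\geq3$ we work with a smaller graph. Let $\mathcal G_k(M)$ be the graph on complementary bases in which $B$ and $B'$ are adjacent if there are partitions $(B,B_2,B_3,\dots,B_k)$ and $(B',B_2',B_3,\dots,B_k)$ of $E$ into bases that differ by a symmetric exchange.

\begin{theorem}\label{Main1}
Let $k\geq3$ and let $M$ be a $k$-matroid realizable over a field of characteristic zero. Then $\mathcal G_k(M)$ is connected. In particular, Conjecture \ref{ConjLason} holds for $M$.
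\end{theorem}

Consequently the strongest part of White's conjecture holds up to one pair of positions.

\begin{corollary}\label{CorPair}
Let $M$ be realizable over a field of characteristic zero. Any two compatible sequences of bases are connected by symmetric exchanges and replacements of the last two bases by a compatible pair. In particular $I_M$ is generated by quadrics, over every field $\K$.
\end{corollary}

The proof of Theorem \ref{Main1} does not construct a path. We split a determinant according to the components of the graph, and show that each part is divisible by the whole. This is done by induction on residues, as for logarithmic forms on hyperplane arrangements. The inductive step rests on the semistability of tensor products of vector bundles on a curve. The device of turning a filtered vector space into a bundle on a ramified cover is due to Faltings and W\"ustholz \cite{FW}. The passage from partitions to arbitrary sequences is Blasiak's \cite{Bl}.

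In a $k$-matroid every set satisfies $|S|\leq k\,r(S)$. When there is a little room in these inequalities, a combinatorial argument removes the assumption of realizability.

\begin{theorem}\label{Main2}
Let $k\geq3$ and let $M$ be an arbitrary $k$-matroid. Suppose that $|S|\leq k\,r(S)-2$ for every nonempty set $S$ with $r(S)<r$. Then $\mathcal G_k(M)$ is connected.
\end{theorem}

We do not prove Conjecture \ref{ConjLason} for all matroids with $k\geq 3$, nor Conjecture \ref{ConjWhite}(3) for all matroids. We also do not decide whether Conjecture \ref{ConjWhite}(1) holds for pairs in characteristic zero. The last section discusses polymatroids, flag varieties and the limits of the method.

\smallskip

Throughout, $d=k-1\geq2$ and $M^d$ is the union of $d$ copies of $M$. We use the matroid union theorem \cite[Chapter 42]{Sch} in two forms. First, a set $A$ can be partitioned into sets independent in $M_1,\dots,M_d$ if and only if $|S|\leq\sum_i r_{M_i}(S)$ for all $S\subset A$. Second, the rank of $A$ in $M^d$ is $\min_{S\subset A}(|A\setminus S|+d\,r(S))$.

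\section{Matroids realizable in characteristic zero}

We begin with a lemma on rational functions.

\begin{lemma}\label{LemmaCurve}
Let $Y$ be a finite-dimensional complex vector space, with subspaces $Y_1,\dots,Y_n$ ($n\geq2$) such that
\begin{equation}\label{EqSparse}
\sum_{i=1}^n\dim(U\cap Y_i)<2\dim U\quad\text{for every subspace }0\neq U\subset Y.
\end{equation}
Let $m\geq2$, let $a_1,\dots,a_n\in\C$ be distinct, and let $\theta_i\in Y_i^2\cdot\Sym^{m-2}Y\subset\Sym^mY$. If
$$\Theta(x)=\sum_{i=1}^n\frac{\theta_i}{x-a_i}$$
is $O(x^{-m})$ as $x\to\infty$, then $\Theta=0$.
\end{lemma}

\begin{proof}
We may assume that $Y\neq0$. Adding a point with $Y_i=0$ and $\theta_i=0$, we may also assume that $n$ is even. Let $\pi:X\to\PP^1$ be the smooth double cover branched exactly over $a_1,\dots,a_n$, and let $P_i=\pi^{-1}(a_i)$. Let $\mathcal E\supset Y\otimes\OO_X$ be the vector bundle whose local sections are the $Y$-valued functions that are regular away from the $P_i$, and have at $P_i$ at most a simple pole with leading coefficient in $Y_i$.

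Write $\mu_{\max}$ for the largest slope (degree divided by rank) of a nonzero subsheaf. We claim that $\mu_{\max}(\mathcal E)<2$. Let $\mathcal F\subset\mathcal E$ be the maximal destabilizing subbundle, and let $\rho$ be its rank. By uniqueness, $\mathcal F$ is preserved by the involution of $X$. Hence its generic fiber is defined over $\C(x)$. So it is the generic fiber of $\pi^*\mathcal U$ for a subbundle $\mathcal U\subset Y\otimes\OO_{\PP^1}$, say of degree $-\delta$. Comparing $\mathcal F$ with its subsheaf $\pi^*\mathcal U$ at the points $P_i$ gives
$$\deg\mathcal F=-2\delta+\sum_i\dim(\mathcal U_{a_i}\cap Y_i).$$
Write $\mathcal U=\bigoplus_j\OO(-\delta_j)$. Over the affine line the $j$-th summand is spanned by a polynomial vector of degree $\delta_j$. The coefficients of these vectors span a subspace $U$ of dimension at most $\rho+\delta$, which contains every fiber $\mathcal U_{a_i}$. By \eqref{EqSparse},
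$$\deg\mathcal F<-2\delta+2(\rho+\delta)=2\rho,$$
and the claim follows.

In characteristic zero, tensor products of semistable bundles on a smooth projective curve are semistable \cite[Theorem 3.1.4]{HL}. Therefore $\mu_{\max}$ is additive in tensor products. As $\Sym^m\mathcal E$ is a direct summand of $\mathcal E^{\otimes m}$, we get $\mu_{\max}(\Sym^m\mathcal E)<2m$.

Near $P_i$ we have $x-a_i=w^2$ for a local coordinate $w$. By the assumption on $\theta_i$, the function $\theta_i/w^2$ is a local section of $\Sym^m\mathcal E$. Thus $\Theta\circ\pi$ is a global section of $\Sym^m\mathcal E$. It vanishes to order at least $m$ at both points over $\infty$. If it were nonzero, it would give a line subbundle of degree at least $2m$, which is impossible.
\end{proof}

A matroid realizable in characteristic zero is realizable over $\C$. Fix vectors $v_e$ that realize $M$ and span $V=\C^r$. For $A\subset E$ let $V_A$ be the span of $\{v_e:e\in A\}$. Choose $t_e\in\C^d$ whose coordinates are algebraically independent over the field generated by the coordinates of all $v_e$. By Laplace expansion, the vectors $v_e\otimes t_e$ realize $M^d$. Regarding $\C^A$ as a coordinate subspace of $\C^E$, put
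$$Z(A)=\Big\{z\in\C^A:\sum_ez_ev_e=0\Big\},\qquad K(A)=\Big\{\kappa\in\C^A:\sum_e\kappa_e\,v_e\otimes t_e=0\Big\}.$$

Call $A$ \emph{cyclic} if $M^d|A$ has no coloops, that is, if no coordinate $\kappa_e$ with $e\in A$ vanishes on $K(A)$. If $S$ attains the minimum in the rank formula for $M^d$, then all elements of $A\setminus S$ are coloops. So a cyclic set has rank $d\,r(A)$ in $M^d$. Hence the vectors $v_e\otimes t_e$, $e\in A$, span $V_A\otimes\C^d$, and
\begin{equation}\label{EqNullity}
\dim K(A)=|A|-d\,r(A).
\end{equation}

Let $A$ be cyclic with $m=\dim K(A)\geq1$. Partition $A$ into classes $\Sigma_1,\dots,\Sigma_n$, two elements being in the same class if their coordinates are proportional on $K(A)$. Put $A_i=A\setminus\Sigma_i$. Then $K(A_i)$ is a hyperplane in $K(A)$, and $A_i$ is cyclic. By \eqref{EqNullity},
$$|\Sigma_i|=dc_i+1,\qquad\text{where }c_i=r(A)-r(A_i).$$
Let $Y=Z(A)^*$, and let $Y_i\subset Y$ be spanned by the coordinates $z_e$ with $e\in\Sigma_i$. Thus $Y_i$ is the annihilator of $Z(A_i)$.

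\begin{lemma}\label{LemmaSparse}
The subspaces $Y_1,\dots,Y_n$ of $Y$ satisfy \eqref{EqSparse}.
\end{lemma}

\begin{proof}
We have $Y=\C^A/L$, where $L=\{(\psi(v_e))_{e\in A}:\psi\in V^*\}$. The kernel of the surjection $\C^{\Sigma_i}\to Y_i$ is $L\cap\C^{\Sigma_i}$, which has dimension $c_i$.

Let $0\neq U\subset Y$. Put $u_i=\dim(U\cap Y_i)$ and $N=\{i:u_i>0\}$. We may assume that $N\neq\emptyset$. Let $\Sigma=\bigcup_{i\in N}\Sigma_i$ and $L'=L\cap\C^\Sigma$. The preimages of the spaces $U\cap Y_i$ in $\C^{\Sigma_i}$ have a direct sum, which maps to $U$ with kernel contained in $L'$. Hence
$$\dim L'\geq\sum_{i\in N}(c_i+u_i)-\dim U.$$
Consider the map
$$L^{\oplus d}\to\C^A,\qquad(\ell^1,\dots,\ell^d)\mapsto\Big(\sum_jt_{e,j}\,\ell^j_e\Big)_{e\in A}.$$
It is injective, since the vectors $v_e\otimes t_e$ span $V_A\otimes\C^d$. Its image is orthogonal to $K(A)$, and it sends $(L')^{\oplus d}$ into $\C^\Sigma$. As $A$ is cyclic, $\C^\Sigma$ is not orthogonal to $K(A)$. Therefore
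$$d\dim L'<|\Sigma|=d\sum_{i\in N}c_i+|N|.$$
Together the two inequalities give $\sum_iu_i-\dim U<|N|/d\leq\frac12\sum_iu_i$.
\end{proof}

An $m$-element set $B\subset A$ is a \emph{cobasis} of $A$ if $A\setminus B$ is a basis of $M^d|A$. Equivalently, the coordinates $\kappa_e$, $e\in B$, form a basis of $K(A)^*$. Suppose that $T$ has $m-1$ elements and lies in a cobasis. Then the elements $e$ for which $T+e$ is a cobasis form the unique circuit of $M^d$ in $A\setminus T$. Denote this circuit by $\Gamma_T$.

Let $\omega$ be an alternating complex function on ordered cobases of $A$. We call $\omega$ \emph{locally linear} if for every such ordered $T$ there is $\psi\in V^*$ with $\omega(T,e)=\psi(v_e)$ for all $e\in\Gamma_T$.

Fix a basis of $K(A)$, and for an ordered cobasis $B$ let $\Delta(B)\neq0$ be the determinant of the projection $K(A)\to\C^B$. The product $\omega(B)\Delta(B)$ does not depend on the ordering. Summing over unordered cobases, define
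$$F_\omega(\kappa,z)=\sum_B\omega(B)\Delta(B)\prod_{e\in B}\frac{z_e}{\kappa_e}.$$

\begin{proposition}\label{PropVanish}
If $\omega$ is locally linear, then $F_\omega(\kappa,z)=0$ for all $z\in Z(A)$ and all $\kappa\in K(A)$ with $\kappa_e\neq0$ for every $e\in A$.
\end{proposition}

\begin{proof}
We use induction on $m$. If $m=1$, then $A=\Gamma_\emptyset$ and the ratio $\Delta(e)/\kappa_e$ does not depend on $e$. So $F_\omega$ is a multiple of $\sum_e\psi(v_e)z_e=0$.

Let $m\geq2$, so that $n\geq2$. Take general $\kappa^0,\kappa^1\in K(A)$ and put $\kappa(x)=\kappa^0+x\kappa^1$. The coordinates of $\kappa(x)$ indexed by $\Sigma_i$ vanish at a single point $a_i$, and the points $a_i$ are distinct. View $\Theta(x)=F_\omega(\kappa(x),\cdot)$ as an element of $\Sym^mY$ depending on $x$. It is $O(x^{-m})$ at infinity. A cobasis meets each class at most once, so the poles are simple, and $\Theta(x)=\sum_i\theta_i/(x-a_i)$.

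We compute the residue $\theta_i$. For $e\in\Sigma_i$, the cobases of $A$ containing $e$ are the sets $T+e$ with $T$ a cobasis of $A_i$. The function $\omega_e(T)=\omega(e,T)$ on cobases of $A_i$ is locally linear. Extending a basis of $K(A_i)$ to a basis of $K(A)$, we see that $\Delta(e,T)$ is the corresponding determinant for $A_i$ multiplied by a constant independent of $T$. Hence
$$\theta_i(z)=\sum_{e\in\Sigma_i}\gamma_e\,z_e\,F_{\omega_e}(\kappa(a_i),z)$$
for some constants $\gamma_e$.

The vector $\kappa(a_i)$ lies in $K(A_i)$ and has no zero coordinate on $A_i$. By induction, the polynomial $F_{\omega_e}(\kappa(a_i),\cdot)$ on $Z(A)$ vanishes on the subspace $Z(A_i)$. So it lies in the ideal generated by $Y_i$. Since also $z_e\in Y_i$, we obtain $\theta_i\in Y_i^2\cdot\Sym^{m-2}Y$.

Lemmas \ref{LemmaCurve} and \ref{LemmaSparse} now give $\Theta=0$. Thus $F_\omega(\kappa^0,\cdot)=0$ for general $\kappa^0$, and the assertion follows by continuity.
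\end{proof}

Now let $M$ be a $k$-matroid. Every element is avoided by $d$ disjoint bases, so $E$ is cyclic and $\dim K(E)=r$. The complementary bases are exactly the cobases of $E$ that are bases of $M$. Fix a component of $\mathcal G_k(M)$. Let $f$ be its indicator function, extended by zero to all $r$-element sets. Write $\det(v_B)$ for the determinant of the vectors indexed by an ordered $r$-element set $B$.

\begin{lemma}\label{LemmaLocal}
The function $\omega(B)=f(B)\det(v_B)$ on cobases of $E$ is locally linear.
\end{lemma}

\begin{proof}
Fix $T$. Put $\Gamma=\Gamma_T$, $\rho=r(\Gamma)$, $h(v)=\det(v_T,v)$ and $g_e=\omega(T,e)$. We have $|\Gamma|=d\rho+1$, and $|S|\leq d\,r(S)$ for all proper subsets $S$ of $\Gamma$.

Suppose that $(g_e)_{e\in\Gamma}$ is not given by a linear form on $V$. Then the vectors $(v_e,g_e)$, $e\in\Gamma$, realize a matroid $M^+$ of rank $\rho+1$. Every $S\subset\Gamma$ satisfies $|S|\leq r_{M^+}(S)+(d-1)r(S)$. By the union theorem, $\Gamma$ is partitioned into a basis $X_1$ of $M^+$ and bases $X_2,\dots,X_d$ of $M|\Gamma$. The set $X_1$ spans $M|\Gamma$ and contains a unique circuit $C$ of $M$. Let $\sum_{e\in C}c_ev_e=0$ be the corresponding relation. Independence in $M^+$ gives $\sum_{e\in C}c_eg_e\neq0$.

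Take any $e_0\in\Gamma$ and partition $E\setminus(T+e_0)$ into $d$ bases. Each of them has exactly $\rho$ elements in $\Gamma$. Removing these elements, we get a partition of $E\setminus(T\cup\Gamma)$ into bases $R_1,\dots,R_d$ of $M/\Gamma$. For every $e\in C$ with $h(v_e)\neq0$,
$$\big(T+e,\ (X_1-e)\cup R_1,\ X_2\cup R_2,\ \dots,\ X_d\cup R_d\big)$$
is a partition of $E$ into bases. Any two of these partitions differ by a symmetric exchange of the first two bases. So $f(T+e)$ takes a single value $f_0$ on such elements. It follows that $g_e=f_0h(v_e)$ for all $e\in C$. Then $\sum_{e\in C}c_eg_e=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
We use induction on $|E|$. Suppose first that $|S|=k\,r(S)$ for some nonempty proper subset $S$. In any partition of $E$ into bases, each basis then meets $S$ in a basis of $S$. So the partitions of $M$ correspond to pairs of partitions of the $k$-matroids $M|S$ and $M/S$. An edge of $\mathcal G_k(M|S)$ or of $\mathcal G_k(M/S)$ lifts to $M$ for any fixed partition of the other minor. Hence $\mathcal G_k(M)$ is connected by induction.

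From now on $|S|<k\,r(S)$ for all nonempty proper $S$. For $s\in\C^E$ consider the linear map
$$\mu_s:K(E)\to V,\qquad\kappa\mapsto\sum_es_e\kappa_ev_e.$$
By the Cauchy--Binet formula, its determinant is
$$D(s)=\sum_B\det(v_B)\Delta(B)\prod_{e\in B}s_e.$$
The monomials of $D$ correspond exactly to the complementary bases. In particular $D$ involves every variable. Let $D_f$ be the sum of those terms of $D$ for which $f(B)=1$.

We claim that $D$ is irreducible. It is homogeneous and of degree one in each variable. In a nontrivial factorization the two factors would therefore be homogeneous, in disjoint sets of variables. All complementary bases would then meet some nonempty proper set in the same number of elements. But the complementary bases are the common bases of $M$ and $(M^d)^*$. By Edmonds' matroid intersection theorem \cite[Chapter 41]{Sch}, their convex hull is
$$\big\{p\in[0,1]^E:\ p(E)=r,\quad |S|-d\,r(S)\leq p(S)\leq r(S)\ \text{ for all }S\subset E\big\}.$$
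The point $(1/k,\dots,1/k)$ lies in the open cube and satisfies the inequalities for nonempty proper $S$ strictly. So this polytope has dimension $|E|-1$, and the claim follows.

Let $H$ be the irreducible hypersurface $D=0$. For $e\in E$ let $H_e\subset H$ be the closed set of those $s$ for which $\mu_s$ kills a nonzero vector of $K(E-e)$. This condition does not involve $s_e$, whereas $D$ does. Hence $H_e\neq H$. Therefore, for general $s\in H$, the kernel of $\mu_s$ contains a vector $\kappa$ with no zero coordinate. Then $z=(s_e\kappa_e)_e$ lies in $Z(E)$. Lemma \ref{LemmaLocal} and Proposition \ref{PropVanish} give
$$D_f(s)=F_\omega(\kappa,z)=0.$$
So $D$ divides $D_f$. These polynomials have the same degree, hence they are proportional. Thus $f$ is constant on complementary bases, and the chosen component is the whole graph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorPair}]
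We use induction on the length $k$, for all realizable matroids at once. There is nothing to prove for $k\leq2$.

Let $k\geq3$. Replace each element by as many parallel copies as it has occurrences in the common union. This gives a $k$-matroid, realizable over the same field, in which both sequences lift to partitions of the ground set. Each allowed step in the new matroid projects to an allowed or a trivial step in $M$. So it is enough to connect two partitions.

By Theorem \ref{Main1} their first bases are joined by a path in $\mathcal G_k$. Each edge of this path is a symmetric exchange in some partition. Any two partitions with the same first basis are connected by the inductive assumption, applied to the remaining $k-1$ bases. Concatenating these steps proves the first assertion.

Every step changes only two bases, and $I_M$ is spanned by the binomials of compatible sequences. So $I_M$ is generated by quadrics.
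\end{proof}

\section{Arbitrary matroids}

In this section $M$ is any $k$-matroid with $k\geq3$. Call $S$ \emph{tight} if $|S|=d\,r(S)$. By submodularity, the tight subsets of an independent set of $M^d$ are closed under union and intersection. Two sets $C_1,C_2$ are \emph{skew} if $r(C_1\cup C_2)=r(C_1)+r(C_2)$. The following lemma takes over the role of Lemma \ref{LemmaLocal}.

\begin{lemma}\label{LemmaSkew}
Let $B$ be a complementary basis, $z\in E\setminus B$ and $I=E\setminus(B+z)$. Let $G$ be the largest tight subset of $I$, and let $C$ be the circuit of $M$ in $B+z$. Let $C_z$ be the connected component of $z$ in $(M/G)|C$. Then $|C_z|\geq2$, and for every $t\in C_z$ the set $B+z-t$ is a complementary basis in the same component of $\mathcal G_k(M)$ as $B$.
\end{lemma}

\begin{proof}
For $t\notin I$, the set $I+t$ is a basis of $M^d$ if and only if $t\notin\cl(G)$. So $z$ is not a loop of $M'=M/G$. As $C$ is a union of circuits of $M'$, we get $|C_z|\geq2$. Also, $B+z-t$ is complementary for every $t\in C\setminus\cl(G)$. Let $C_1$ consist of those $t\in C\setminus\cl(G)$ for which $B+z-t$ lies in the component of $B$, and let $C_2$ be the rest of $C\setminus\cl(G)$. It is enough to show that $C_1$ and $C_2$ are skew in $M'$.

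Let $\rho$ be the rank of $M'$. The set $I\setminus G$ has $d\rho-1$ elements, is a union of $d$ independent sets of $M'$, and has no nonempty subset that is tight in $M'$. Call a hyperplane $H$ of $M'$ \emph{good} if $I\setminus G$ can be partitioned into a basis $X$ of $H$ and $d-1$ bases of $M'$. Adjoin to these parts a partition of $G$ into $d$ bases of $M|G$. For $t\in C\setminus H$, adding $t$ to the part containing $X$ gives a partition of the complement of $B+z-t$ into bases. For two choices of $t$ the resulting partitions of $E$ differ by a symmetric exchange. Hence every good hyperplane contains $C_1$ or $C_2$.

Fix one such partition $X_1,\dots,X_d$, with $|X_1|=\rho-1$. All closures below are taken in $M'$. Form the exchange digraph on $I\setminus G$: there is an arc $e\to e'$ if, for some $i$, we have $e\in\cl(X_i)\setminus X_i$ and $e'$ lies on the fundamental circuit of $e$ in $X_i$. Call the elements outside $\cl(X_1)$ \emph{targets}. The set of elements that cannot reach a target is spanned by its intersection with each $X_i$. It is therefore tight, and so it is empty.

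Order $X_2=\{b_1,\dots,b_\rho\}$ by nondecreasing distance to the targets. Take a shortest path from $b_j$ to a target. Let each element of the path take the place of its successor, move the last element to $X_1$, and remove $b_j$ from $X_2$. As in the matroid partition algorithm, the absence of shortcuts ensures that the replacements preserve the independence and the span of each part. After these moves all parts but the second are bases, and the second becomes a basis when $b_j$ is put back. The elements $b_{j+1},\dots,b_\rho$ are not on the path. We thus obtain a good hyperplane $H_j$ that contains $b_{j+1},\dots,b_\rho$ but not $b_j$.

We show by induction on $j$ that $C_1,C_2$ are skew in $M_j=M'/\{b_{j+1},\dots,b_\rho\}$. The matroid $M_0$ has rank zero. For the inductive step suppose, by symmetry, that $C_1\subset H_j$. Then $b_j$ is not spanned by $C_1$ in $M_j$. Skewness in $M_{j-1}=M_j/b_j$ gives, for ranks in $M_j$,
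$$r(C_1\cup C_2+b_j)=r(C_1+b_j)+r(C_2+b_j)-1=r(C_1)+r(C_2+b_j).$$
So $C_1$ is skew to $C_2+b_j$, and hence to $C_2$. The case $j=\rho$ finishes the proof.
\end{proof}

Let $R$ be the matroid on $E$ induced by the submodular function $d\,r(\cdot)-1$. A set is independent in $R$ if each of its nonempty subsets $S$ satisfies $|S|\leq d\,r(S)-1$. The rank function is
\begin{equation}\label{EqDilworth}
r_R(W)=\min\Big(|W_0|+\sum_{j\geq1}\big(d\,r(W_j)-1\big)\Big),
\end{equation}
where the minimum is over partitions $W=W_0\cup W_1\cup\dots$ with $W_j\neq\emptyset$ for $j\geq1$; see \cite[Chapter 48]{Sch}.

For a complementary basis $B$ let $\tau(B)\geq1$ be the number of minimal nonempty tight subsets of $E\setminus B$. These subsets are pairwise disjoint circuits of $R$. Every tight subset of $E\setminus B$ either contains or avoids each of them.

\begin{lemma}\label{LemmaDescent}
Under the assumption of Theorem \ref{Main2}, every component of $\mathcal G_k(M)$ contains a basis $B$ with $\tau(B)=1$.
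\end{lemma}

\begin{proof}
Choose $B$ with minimal $\tau(B)$ in the component, and suppose that $\tau(B)\geq2$. Choose $z$ in a minimal nonempty tight subset of $E\setminus B$. Put $I=E\setminus(B+z)$, and let $G$ be the largest tight subset of $I$. It contains the other $\tau(B)-1$ minimal tight sets, so $G\neq\emptyset$.

A \emph{state} is a partition $(B',I',z')$ of $E$, with $z'$ a single element, such that $B'$ lies in our component and $G$ is the largest tight subset of $I'$. By minimality of $\tau(B)$, in every state $z'$ lies in a minimal tight subset $\Gamma_{z'}$ of $I'+z'$. There are two kinds of moves between states:
\begin{enumerate}
\item swap $z'$ with an element of $\Gamma_{z'}\cap I'$,
\item swap $z'$ with an element of $C_{z'}\cap B'$, where $C_{z'}$ is as in Lemma \ref{LemmaSkew}.
\end{enumerate}

Let $W$ be the set of all $z'$ occurring in states reachable from $(B,I,z)$. Then $W\cap G=\emptyset$, and in each reachable state both $\Gamma_{z'}$ and $C_{z'}$ lie in $W$. The first of these sets is a circuit of $R$, and the second is a union of circuits of $M/G$. So both moves preserve the closure of $I'\cap W$ in $R$ and the closure of $B'\cap W$ in $M/G$, and both closures contain $z'$. Since $I\setminus G$ is independent in $R$, we conclude that
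$$r_R(W)=|I\cap W|,\qquad r_{M/G}(W)\leq|B\cap W|.$$
As $G$ is tight and $I$ is independent in $M^d$, it follows that
$$|I\cap W|\leq d\,r_{M/G}(W)\leq d\,|B\cap W|.$$

Take a partition of $W$ attaining the minimum in \eqref{EqDilworth}. Since $G\neq\emptyset$, we have $r_R(W)<dr-1$. So no $W_j$ with $j\geq1$ is spanning, and $|W_j|\leq k\,r(W_j)-2$ by assumption. Therefore
$$|B\cap W|+1=|W|-r_R(W)\leq\sum_{j\geq1}\big(r(W_j)-1\big)\leq\frac{r_R(W)}d=\frac{|I\cap W|}d.$$
This contradicts the previous inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
We first check that every proper subset $S$ of $E$ satisfies $|S|\leq r(S)+r_R(S)$. Take a partition $S_0,S_1,\dots$ of $S$ attaining the minimum in \eqref{EqDilworth}. If some $S_j$ with $j\geq1$ is spanning, then $r(S)+r_R(S)\geq kr-1\geq|S|$. Otherwise, as $2d\geq k$, we have
$$\tfrac dk|S_j|\leq d\,r(S_j)-\tfrac{2d}k\leq d\,r(S_j)-1\qquad(j\geq1).$$
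Hence $\frac dk|S|\leq r_R(S)$, and we add the inequality $\frac1k|S|\leq r(S)$.

The union of $M$ and $R$ has rank at most $r+(dr-1)=|E|-1$. So $E$ is a circuit of this union, and in particular the union has no coloops. We apply a theorem of Hanaka, Iwamasa, Kobayashi, Okada and Saito \cite{HIKOS}. It concerns tuples of pairwise disjoint bases of given matroids, one basis of each. If the union of the matroids has no coloops, then any two such tuples are connected by steps that replace one element of one basis by an unused element.

Consider the partitions $(B,I,z)$ of $E$ into a basis of $M$, a basis of $R$ and one more element. In each of them $I+z$ is a basis of $M^d$, so $B$ is complementary. Conversely, every $B$ with $\tau(B)=1$ occurs in such a partition: take $z$ in the unique minimal tight set.

By the quoted theorem these partitions are connected by swaps of $z$ with an element of $I$ or of $B$. A swap of the first kind does not change $B$. For a swap of the second kind we apply Lemma \ref{LemmaSkew}. Here $G=\emptyset$, so $C_z$ is the whole circuit in $B+z$, and the swap keeps $B$ in its component. Thus all bases with $\tau=1$ lie in one component of $\mathcal G_k(M)$. Lemma \ref{LemmaDescent} completes the proof.
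\end{proof}

\section{Remarks}

Corollary \ref{CorPair} reduces the strongest form of White's conjecture to its shortest case.

\begin{corollary}
A matroid realizable in characteristic zero satisfies Conjecture \ref{ConjWhite}(1) if and only if it satisfies it for sequences of length two.
\end{corollary}

Ercan \cite[Theorem 13.2]{Er} verified the case of length two, with computer assistance, for all matroids of rank or corank at most eight. So in characteristic zero all three parts of Conjecture \ref{ConjWhite} hold in this range.

\smallskip

Herzog and Hibi \cite{HH} extended White's conjecture to discrete polymatroids.

\begin{remark}
Let $P$ be the discrete polymatroid with rank function $A\mapsto\dim\sum_{i\in A}W_i$, where $W_1,\dots,W_n$ are subspaces of a complex vector space. Then the toric ideal of $P$ is generated by quadrics.
\end{remark}

Indeed, given two sequences of bases of $P$ with the same sum $u$, choose $u_i$ general vectors in each $W_i$. By Rado's theorem, a set of these vectors is a basis exactly when its vector of counts is a basis of $P$. Both sequences therefore lift to partitions into bases, and Corollary \ref{CorPair} applies.

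Sums of rank functions of matroids realizable over $\C$ are of this form, and the bases of the sum are the sums of bases. It follows that a torus orbit closure in a complex flag variety of type $A$, mapped to projective space by any dominant weight, has its ideal generated by linear forms and quadrics.

\smallskip

It matters that all bases come from the same matroid. The multigraded statement fails even for a flag of quotients. Take a set $X=\{x_1,x_2,x_3\}$ of general points on a projective line, and a set $U=\{u_1,u_2\}$ of general points on a second line meeting the first in a point $p$. Take a set $W=\{w_1,\dots,w_4\}$ of general points on a line skew to their plane. This realizes a matroid $M_1$ of rank five. Projecting from $p$, and identifying the image of $U$ with a general point of the third line, gives a quotient $M_2$ of rank three. Let $M_3$ be the rank one quotient of $M_2$ whose set of loops is $U$. Consider the two partitions
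$$(x_1u_1u_2w_1w_2,\ x_2w_3w_4,\ x_3),\qquad(x_1x_2u_1w_1w_2,\ x_3u_2w_3,\ w_4)$$
into bases of $M_1,M_2,M_3$. Every basis of $M_1$ has two elements in $W$, and every basis of $M_2$ has one element in $X$. So no step changing only two bases moves the third basis from $X$ to $W$. The corresponding orbit closure in $\mathrm{Fl}(1,3,5;9)$ thus has a cubic minimal generator in its multihomogeneous ideal.

\smallskip

Finally, the characteristic is used only in Lemma \ref{LemmaCurve}, and there the assumption cannot simply be dropped. In characteristic two let $y_1+y_2+y_3=0$, with the $y_i$ spanning a plane $Y$, and let $Y_i$ be spanned by $y_i$. Condition \eqref{EqSparse} holds. Nevertheless $\sum_iy_i^2/(x-a_i)$ is nonzero and is $O(x^{-2})$.

\end{document}
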